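\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}
\title{Sharp lower tail asymptotics for the log-gamma polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The partition function $Z_n$ of the log-gamma polymer on an $n\times n$ square depends on a parameter $\theta>0$. We determine the lower tail probabilities and the Laplace transform of $Z_n$ up to a factor $1+o(1)$, with explicit constants, uniformly from the edge of the Tracy--Widom window to the large deviation regime. As consequences, we find exact asymptotics for the negative moments of $Z_n$, and the range in which the Tracy--Widom law gives the lower tail with vanishing relative error. No restriction is placed on $\theta$.
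\end{abstract}

\section{Introduction and statement of results}

We are concerned with the behavior as $n\to+\infty$ of
\begin{equation}
\PP(\log Z_n\le ns)\quad\mbox{and}\quad D_n(s):=\EE\exp(-e^{-ns}Z_n),\qquad Z_n=\sum_{\pi}\prod_{(i,j)\in\pi}\omega_{i,j}.
\end{equation}
The sum runs over up-right lattice paths from $(1,1)$ to $(n,n)$. The $\omega_{i,j}$ are independent with density $x^{-2\theta-1}e^{-1/x}/\Gamma(2\theta)$ on $(0,+\infty)$, and $\theta>0$ is fixed. This is Sepp\"al\"ainen's log-gamma polymer \cite{Se}. With $\psi=\Gamma'/\Gamma$, put
\[
s_*=-2\psi(\theta),\qquad \sigma=(-\psi''(\theta))^{1/3}.
\]
By \cite{BCR} for small $\theta$ and \cite[Theorem 2.1]{KQ} for all $\theta$,
\begin{equation}\label{TW}
\lim_{n\to+\infty}\PP(\log Z_n\le ns_*+\sigma n^{1/3}x)=F_{\rm GUE}(x),\qquad x\in\mathbb R,
\end{equation}
where $F_{\rm GUE}$ is the Tracy--Widom distribution. Its left tail is known \cite{DIK,BBD}:
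\begin{equation}\label{TWtail}
\log F_{\rm GUE}(-x)=-\frac{x^3}{12}-\frac{\log x}{8}+\frac{\log 2}{24}+\zeta'(-1)+o(1),\qquad x\to+\infty,
\end{equation}
where $\zeta$ is Riemann's zeta function. We seek a formula of the same precision for the polymer itself, for $s<s_*$.

\medskip
The link with Muttalib--Borodin determinants comes from \cite[Theorem 3.8]{COSZ}, restated in \cite[Proposition 1.4]{BCR}. For any $x_0>\theta$,
\begin{equation}\label{COSZ}
D_n(s)=\frac{e^{-n^2\theta s}}{\Gamma(2\theta)^{n^2}n!}\int_{(x_0+i\mathbb R)^n}\prod_{j<k}\frac{(z_k-z_j)\sin\pi(z_j-z_k)}{\pi}\prod_{j=1}^n w(z_j)\frac{dz_j}{2\pi i},
\end{equation}
where $w(z)=e^{nsz}\Gamma(z-\theta)^n\Gamma(z+\theta)^n$. The integrand contains two different Vandermonde determinants, one in $z$ and one in $e^{2\pi iz}$. The weight is complex and varies with $n$.

\medskip
Upper tail large deviations of $\log Z_n$ were computed by Georgiou and Sepp\"al\"ainen \cite{GS}. The lower tail was left open there, see also \cite{Ja}. Bounds for moderate deviations can be found in \cite{BSS}. The closest work to ours is that of Claeys and Mauersberger \cite{CM}, who conjectured an expression for the coefficient of $n^2$ in the logarithm of the lower tail probability. Their derivation rests on an unproved comparison of two Fredholm determinants. We use neither that comparison nor their expression, and we do not assert that the function $F$ below agrees with it.

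More is known for some related models. Rate functions were obtained in \cite{Jo} at zero temperature and in \cite{DLM} for the $q$-deformed polynuclear growth, and \cite{CMR} gives refined expansions related to the latter. For the KPZ equation, the Laplace transform was analyzed in \cite{CC}, and up to the constant term in \cite{CCR}. The works \cite{CC,CCR,CMR} use $2\times2$ Riemann--Hilbert (RH) problems attached to integrable kernels. For the log-gamma polymer, we are not aware of a result or a prediction for any term after the first. Here we obtain all terms that do not tend to zero.

\medskip
Our formulas involve the map
\begin{equation}\label{J}
J(v)=v-\frac1\pi\arctan\frac cv,\qquad v\in\CC\setminus[-ic,ic],\qquad c>0,
\end{equation}
with $J(v)\sim v$ at $\infty$. Let $a=\sqrt{c^2+c/\pi}$. For $k=0,1,\ldots$, let $v_k$ be the positive solution of $J(v_k)=\theta+k$, and set
\begin{equation}\label{sc}
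m_k=\frac{v_k}{v_k^2+a^2},\qquad \mathsf s(c)=s_*-2\sum_{k=0}^\infty\Big(\frac1{\theta+k}-m_k\Big).
\end{equation}

\begin{proposition}\label{prop:c}
The function $\mathsf s$ is a real analytic bijection from $[0,+\infty)$ to $(-\infty,s_*]$, and $\mathsf s'<0$. Let $c(s)$ be its inverse, and define
\begin{equation}\label{F}
F(s)=\frac1\pi\int_s^{s_*}(r-s)\,c(r)\,dr,\qquad\mbox{so that}\quad F''(s)=\frac{c(s)}{\pi}.
\end{equation}
Then $F$ is analytic on $(-\infty,s_*]$, and as $\delta\to0$,
\begin{equation}\label{Fexp}
F(s_*-\delta)=\frac{\delta^3}{12\sigma^3}-\frac{\beta\,\delta^4}{16\sigma^6}+\bigO(\delta^5),\qquad \beta:=\frac{\pi^2}6-\frac{\psi^{(4)}(\theta)}{12\psi''(\theta)}.
\end{equation}
\end{proposition}

We also define, for $s<s_*$,
\begin{equation}\label{G}
G=\frac1{12}\log|F'''|-\frac18\log F''+\frac1{24}\log(1+\pi^2F'')-\frac{\pi^2}6F''.
\end{equation}
A sequence $s=s_n$ is called \emph{admissible} if it is bounded below and $n^{2/3}(s_*-s)\to+\infty$. We can now state the main theorem.

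\begin{theorem}\label{thm:main}
Let $\theta>0$, let $s$ be admissible, and put $\kappa=n|F'(s)|$. As $n\to+\infty$,
\begin{align}
D_n(s)&=\exp\Big(-n^2F(s)-\frac{\log n}{12}+G(s)+\zeta'(-1)+o(1)\Big),\label{mainD}\\
\PP(\log Z_n\le ns)&=\frac{D_n(s)}{\Gamma(1+\kappa)}\exp\Big(-\frac{F''(s)}2\log^2(1+\kappa)+o(1)\Big).\label{mainP}
\end{align}
In particular, for fixed $s<s_*$,
\[
\PP(\log Z_n\le ns)=\exp\big(C_1n^2+C_2n\log n+C_3n+C_4\log^2n+C_5\log n+C_6+o(1)\big),
\]
where, with all functions evaluated at $s$,
\begin{align*}
&C_1=-F,\qquad C_2=-|F'|,\qquad C_3=|F'|(1-\log|F'|),\qquad C_4=-\tfrac12F'',\\
&C_5=-\tfrac7{12}-F''\log|F'|,\qquad C_6=\zeta'(-1)+G-\tfrac12\log(2\pi|F'|)-\tfrac12F''\log^2|F'|.
\end{align*}
\end{theorem}

\begin{remark}
As a formal check, let $\theta\to0$ with $\theta s$ fixed. Only the term $k=0$ of \eqref{sc} matters, and $F''(s)\sim s^{-2}-\theta^2/4$. This is the second derivative of the rate function for exponential last passage percolation \cite{Jo}.
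\end{remark}

Since Theorem \ref{thm:main} covers all scales between $n^{1/3}$ and $n$, it has the following consequences.

\begin{theorem}\label{thm:cor}
Let $\theta>0$. The following hold as $n\to+\infty$.
\begin{itemize}
\item[(a)] Let $\kappa=\bigO(n)$ with $n^{1/3}\kappa\to+\infty$, and define $s$ by $n|F'(s)|=\kappa$. Then
\begin{equation}\label{mom}
\EE Z_n^{-\kappa}\sim\sqrt{\frac{2\pi}{F''(s)}}\;\frac{e^{-\kappa ns}D_n(s)}{\Gamma(\kappa)}.
\end{equation}
\item[(b)] For fixed $\kappa>0$,
\[
\EE Z_n^{-\kappa}\sim\frac{2^{5/12}\sqrt\pi\,e^{\zeta'(-1)+\beta\kappa^2}}{\kappa^{5/16}\,\Gamma(\kappa)}\,(\sigma^3n)^{11/48}\exp\Big(2\kappa\psi(\theta)\,n+\frac43(\sigma\kappa)^{3/2}\sqrt n\Big).
\]
\item[(c)] If $x\to+\infty$ and $x=\bigO(n^{1/6})$, then
\[
\frac{\PP(\log Z_n\le ns_*-\sigma n^{1/3}x)}{F_{\rm GUE}(-x)}\sim\frac{e^{\beta\kappa_0^2}}{\Gamma(1+\kappa_0)},\qquad \kappa_0=\frac{x^2}{4\sigma n^{1/3}}.
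\]
Thus the ratio tends to $1$ for $x=o(n^{1/6})$, and this range cannot be enlarged to $x=\bigO(n^{1/6})$.
\end{itemize}
\end{theorem}

Our method is the one Charlier \cite{Ch} used for Muttalib--Borodin determinants with Fisher--Hartwig singularities, which builds on Claeys and Wang \cite{CW} and Claeys and Romano \cite{CR}. The biorthogonal polynomial of \eqref{COSZ} is the first entry of a $1\times2$ RH problem whose two entries live on different surfaces, here a plane and a cylinder. The map $J$ glues them into a sphere, where the problem becomes scalar with nonlocal jumps. The determinant is then recovered from the first correction to the global parametrix, and no Christoffel--Darboux formula is needed. Up to an affine change of variables, \eqref{J} is the map of \cite{CW}.

Some further ingredients are needed. Because the weight is complex, the gluing takes place along a segment of $i\mathbb R$ that does not lie on the contour of \eqref{COSZ}. In place of the product over degrees used in \cite{Ch}, we integrate in $s$ up to the Tracy--Widom window, in the spirit of \cite{DIK,CCR}; this fixes the constant. The small jumps are smoothed out as in \cite{MM}, which keeps the estimates uniform when the segment shrinks. Finally, log-concavity leads from \eqref{mainD} to \eqref{mainP}.

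\begin{remark}
We treat only the square, and we give no rate for the terms $o(1)$, because we use \eqref{TW} without a rate.
\end{remark}

\paragraph{Outline.} Section \ref{sec:eq} contains the proof of Proposition \ref{prop:c} and the construction of the $g$-functions. The RH problem is set up in Section \ref{sec:Y} and analyzed in Sections \ref{sec:loc}--\ref{sec:conv}. Formula \eqref{mainD} is proved in Section \ref{sec:D}, and the remaining statements in Section \ref{sec:P}. Boundary values from the left and right of a contour carry the subscripts $L$ and $R$.

\section{Equilibrium problem}\label{sec:eq}

\subsection{The map $J$ and the proof of Proposition \ref{prop:c}}

We have
\begin{equation}\label{Jder}
J'(v)=\frac{v^2+a^2}{v^2+c^2},\qquad \partial_cJ(v)=-\frac{v}{\pi(v^2+c^2)}.
\end{equation}
Define $b>0$ by $J(ia)=ib$, and let $\II=[-ib,ib]$. By \eqref{Jder}, $db/dc=a/c$.

\begin{lemma}\label{lem:J}
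There are a closed curve $\gamma$ through $\pm ia$ and conformal bijections
\[
I_1:\CC\setminus\II\to\mathrm{ext}\,\gamma,\qquad I_2:(\CC/\mathbb Z)\setminus\II\to\mathrm{int}\,\gamma\setminus\{\pm ic\},
\]
such that $J(I_1(z))=z$, and $J(I_2(z))=z$ for $|\re z|<\frac12$. Both maps are odd and commute with conjugation. On $\II$ we have $I_{1,R}=I_{2,L}$ and $I_{1,L}=I_{2,R}$. If $0<\re z<\frac12$ and $\im z>0$, then $I_1(z)$ and $I_2(z)$ lie in the open first and second quadrants respectively. The same holds for $I_{1,R}$ and $I_{2,R}$ on $(0,ib)$.
\end{lemma}

\begin{proof}
As $v$ runs from $ic$ to $i\infty$, $J(v)$ runs down the imaginary axis from $i\infty$ to $ib$ and back. The right side of $(-ic,ic)$ is mapped onto $-\frac12+i\mathbb R$. By \eqref{Jder}, $J$ is therefore the Schwarz--Christoffel map of $\{\re v>0\}$ onto
\[
\{\re z>-\tfrac12\}\setminus\{it:|t|\ge b\}.
\]
Let $K$ be its inverse, which preserves the sign of the imaginary part. Put $(I_1,I_2)=(K(z),-K(-z))$ for $\re z>0$ and $(I_1,I_2)=(-K(-z),K(z))$ for $\re z<0$, with $I_2$ restricted to $|\re z|\le\frac12$. By Schwarz reflection, both functions are analytic across the two slits, and $I_2$ is $1$-periodic. The claims follow with $\gamma=K(\II)\cup(-K(\II))$.
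\end{proof}

From \eqref{Jder} we obtain, at fixed $z$,
\begin{equation}\label{dc}
\partial_cI_j=\frac{I_j}{\pi(I_j^2+a^2)},\qquad\mbox{and in particular}\qquad \frac{dv_k}{dc}=\frac{m_k}{\pi}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:c}]
By the implicit function theorem, the $v_k$ are analytic in a common complex neighborhood of any $c\ge0$, with $v_k=\theta+k+\bigO(k^{-1})$. The terms in \eqref{sc} are then $\bigO(k^{-3})$, and they vanish at $c=0$. By \eqref{dc},
\[
\frac{dm_k}{dc}=-2\Big(c+\frac1\pi\Big)\frac{v_k(v_k^2+c^2)}{(v_k^2+a^2)^3}<0 .
\]
Hence $\mathsf s'<0$. Since $m_k\le1/(2a)$, monotone convergence gives $\mathsf s(c)\to-\infty$ as $c\to+\infty$. Inserting $v_k=\theta+k+\frac{c}{\pi(\theta+k)}+\ldots$, we find $\mathsf s'(c)=-\frac{2\sigma^3}\pi\big(1+\frac{6\beta}{\pi}c+\bigO(c^2)\big)$. This yields \eqref{Fexp}.
\end{proof}

\subsection{The functions $g_1$ and $g_2$}

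From now on $s<s_*$ and $c=c(s)$. The product formula for $\Gamma$ and \eqref{sc} give
\[
\phi(z):=\log\frac{\Gamma(\theta-z)}{\Gamma(\theta+z)}-sz=\sum_{k=0}^\infty\Big(\log\frac{\theta+k+z}{\theta+k-z}-2m_kz\Big),
\]
with cuts $\pm[\theta,+\infty)$ and $\phi(0)=0$. Its counterpart in the $v$-plane, with cuts $\pm[v_0,+\infty)$, is
\begin{equation}\label{h}
h(v)=\sum_{k=0}^\infty\Big(\log\frac{v_k+v}{v_k-v}-2m_kv\Big),\qquad h'(v)=(v^2+a^2)\sum_{k=0}^\infty\frac{2m_k}{v_k^2-v^2}.
\end{equation}
We define
\begin{equation}\label{g}
g_1=\phi-h\circ I_1,\qquad g_2=-h\circ I_2,\qquad \varphi=h\circ I_1-h\circ I_2.
\end{equation}
We only use $\varphi$ in the strip $|\re z|<\theta_0:=\frac12\min(\theta,1)$. It is odd, commutes with conjugation, and satisfies $\varphi_L=-\varphi_R$ on $\II$.

\begin{proposition}\label{prop:g}
The functions $g_1$ and $g_2$ are bounded and analytic in $\CC\setminus\II$ and $(\CC/\mathbb Z)\setminus\II$ respectively. Moreover,
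\begin{equation}\label{flow}
g_1(z)=\frac{F'(s)}z+\bigO(z^{-3})\quad\mbox{as }z\to\infty,\qquad \partial_s\varphi(z)=I_2(z)-I_1(z).
\end{equation}
\end{proposition}

\begin{proof}
The points $\pm v_k$ lie outside $\gamma$, which settles the claim for $g_2$. The $k$-th term of $g_1$ is
\[
\log\frac{(\theta+k+z)(v_k-I_1(z))}{(\theta+k-z)(v_k+I_1(z))}-2m_k(z-I_1(z)).
\]
It is analytic in $\CC\setminus\II$, vanishes at $\infty$, and is $\bigO(k^{-3})$ on $\II$. By the maximum principle the series converges uniformly.

Since $I_1(z)=z+\frac c{\pi z}+\ldots$, the coefficient of $1/z$ in $g_1$ is $2\sum_k(\theta+k-v_k+cm_k/\pi)$. It vanishes at $c=0$, and by \eqref{dc} its $c$-derivative is $c\,\mathsf s'(c)/\pi$. Hence it equals $F'(s)$. Finally, \eqref{dc} and \eqref{h} give
\[
\partial_ch(v)=-\frac{v\,h'(v)}{\pi(v^2+a^2)}-\mathsf s'(c)\,v.
\]
So the total $c$-derivative of $h(I_j(z))$ is $-\mathsf s'(c)I_j(z)$, which proves the last identity.
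\end{proof}

\subsection{The function $\varphi$ near $ib$}

Let $J_2=\frac12J''(ia)=-\pi ia/c$. Define $\xi$ near $z=ib$ by $z-ib=J_2\xi^2$, with the sign chosen so that
\begin{equation}\label{Iexp}
I_{1}=ia+\xi+d_2\xi^2+d_3\xi^3+\ldots,\qquad I_{2}=ia-\xi+d_2\xi^2-d_3\xi^3+\ldots
\end{equation}

\begin{lemma}\label{lem:local}
Let $y=1+\pi c$. We have $\varphi=\frac43\alpha\xi^3(1+3\rho\xi^2+\bigO(\xi^4))$, where
\[
\alpha=\frac1{|F'''(s)|},\qquad 5\rho-d_3=\frac{2\alpha}3\frac{d}{ds}\log\big(\alpha|J_2|^{-3/2}\big),\qquad d_2^2-d_3=\frac{1+4y-8y^2}{24a^2}.
\]
\end{lemma}

\begin{proof}
The function $\varphi$ is odd in $\xi$, and it has no linear term because $h'(ia)=0$. Call its cubic coefficient $\frac43\alpha$. By \eqref{flow}, $\partial_s\varphi=-2\xi-2d_3\xi^3+\ldots$ at fixed $z$. Comparing the coefficients of $\xi$ gives $i\alpha\,db/ds=J_2$, that is, $\alpha=-\pi\mathsf s'(c)=1/|F'''|$. Comparing those of $\xi^3$ gives
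\[
\tfrac43\alpha\,\tfrac d{ds}\log(\alpha J_2^{-3/2})-10\rho=-2d_3.
\]
Next, \eqref{Jder} gives $J(ia+t)=ib+J_2(t^2+j_3t^3+j_4t^4+\ldots)$ with $j_3=\frac{1-4y}{3ia}$ and $j_4=\frac{y-2y^2}{a^2}$. Inverting this series, we find $d_2^2-d_3=\frac12j_4-\frac38j_3^2$.
\end{proof}

\subsection{Choice of the contours}\label{sec:contours}

Fix $s_0<s_*$. Unless stated otherwise, constants are now independent of $n$ and of $s\in[s_0,s_*)$. In this range $a^2\asymp c\asymp s_*-s$.

To treat small $a$, put $q=c/a$, so that $\pi a=q/(1-q^2)$ and $q\in(0,q_0]$ with $q_0<1$. The functions
\[
a^{-1}J(a\hat v)=\hat v-\frac{1-q^2}q\arctan\frac q{\hat v}\qquad\mbox{and}\qquad a^{-3}h(a\hat v)
\]
are analytic in $q$ at $q=0$, where they equal $\hat v-1/\hat v$ and $\sigma^3(\hat v+\hat v^3/3)$. By Rouch\'e's theorem, $b/a$, $a^{-1}I_j(a\hat z)$ and $a^{-3}\varphi(a\hat z)$ extend continuously to $q=0$ for bounded $\hat z$. The limit of the last function is $\frac{\sigma^3}3(\hat z^2+4)^{3/2}$. For bounded $z/a$, we may therefore argue by compactness in $q\in[0,q_0]$.

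Let $\eta=(3\varphi/4)^{1/3}=\alpha^{1/3}\xi+\ldots$. For a small fixed $r>0$, $\eta^2$ is a conformal map of the disk $\mathcal D=\{|z-ib|\le2ra\}$, and $|\eta|\asymp a$ on the annulus $\mathcal A=\{ra\le|z-ib|\le2ra\}$. In $\mathcal D\setminus\II$ we have $\arg\eta\in(0,\pi)$, with $\arg\eta=0$ on the right side of $\II$.

Let $\Sigma_R$ consist of a curve and its complex conjugate. The curve follows $\arg\eta=\pi/3$ from $ib$ to $\partial\mathcal D$, and then goes vertically upwards. Let $\Sigma_L=-\Sigma_R$. The two unbounded regions between $\Sigma_L$ and $\Sigma_R$ form the lens $\mathcal L$. The regions to the left and right of $\mathcal L\cup\II$ are denoted $\Omega_L$ and $\Omega_R$.

Let $\mathcal N_R$, $\mathcal N_L$, $\mathcal N_0$ be the sets of points with $|z\mp ib|\ge ra$ that are within distance $\epsilon a$ of $\Sigma_R$, $\Sigma_L$, $\II$, and that lie in $\Omega_R$, $\Omega_L$, $\Omega_R$ respectively. For small $r$ and $\epsilon$, these sets are disjoint, and they and $\mathcal D$ lie in $|\re z|<\theta_0/2$.

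\begin{lemma}\label{lem:sign}
If $\epsilon>0$ is small enough, then $-\re\varphi\ge\epsilon a^3\log(2+|z|/a)$ on $\mathcal N_R$, and $\re\varphi\ge\epsilon a^3\log(2+|z|/a)$ on $\mathcal N_L\cup\mathcal N_0$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to consider $z=x+it$ with $x,t\ge0$. By \eqref{Jder} and \eqref{h},
\[
\varphi'=H(I_1^2)-H(I_2^2),\qquad H(u)=\sum_k2m_k\frac{u+c^2}{v_k^2-u}.
\]
The imaginary part of $H(u)$ has the sign of $\im u$. Lemma \ref{lem:J} then gives $\partial_t\re\varphi=-\im\varphi'<0$ for $x,t>0$, and also on the right side of $(0,ib)$. The rescaled limit at $q=0$ has the same property.

Since $\varphi(ib)=0$, it follows that $\re\varphi_R>0$ on $(-ib,ib)$. Since $\varphi<0$ on $\arg\eta=\pi/3$, it also follows that $\re\varphi<0$ on $\Sigma_R\setminus\{\pm ib\}$. Compactness proves the lemma for bounded $|z|/a$.

It remains to treat $z\in\mathcal N_R$ with $t/a$ large, where $x\asymp a$. On $\II$, the functions $\phi$ and $h\circ I_j$ are $\bigO(a^3)$. By the maximum principle $g_1,g_2=\bigO(a^3)$, so $\varphi=\phi+\bigO(a^3)$. For $\lambda>0$,
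\[
\re\psi(\lambda+it)-\psi(\lambda)=\sum_{k=0}^\infty\frac{t^2}{(\lambda+k)((\lambda+k)^2+t^2)}\ge\frac12\log\Big(1+\frac{t^2}{\lambda^2}\Big).
\]
As $\phi'(z)=-s-\psi(\theta+z)-\psi(\theta-z)$, we obtain $\re\phi'(x'+it)\le Ca^2-\log(1+\frac{t^2}{4\theta^2})$ for $0\le x'\le x$. Since $\re\phi=0$ on $i\mathbb R$, integration gives
\[
\re\varphi\le Ca^3-C^{-1}a\log(1+t^2).
\]
We conclude using $\log(1+t^2)\ge\min(1,a^2)\log(1+t^2/a^2)$.
\end{proof}

\section{Asymptotic analysis of $Y$: first steps}\label{sec:Y}

\subsection{A differential identity}

Let $\mathcal E_n$ be the span of the functions $e_k(z)=e^{\pi i(2k-n+1)z}$, $0\le k<n$. By \eqref{COSZ} and Andr\'eief's identity, $D_n(s)$ is a nonzero constant times
\[
e^{-n^2\theta s}\det(\mu_{jk})_{j,k=0}^{n-1},\qquad \mu_{jk}=\int_{x_0+i\mathbb R}z^je_k(z)w(z)\,dz.
\]
Since $D_n(s)>0$, there is a unique polynomial $p(z)=z^n+p_1z^{n-1}+\ldots$ such that
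\begin{equation}\label{ortho}
\int_{x_0+i\mathbb R}p(z)e(z)w(z)\,dz=0\qquad\mbox{for all }e\in\mathcal E_n.
\end{equation}
We have $\partial_s\mu_{jk}=n\mu_{j+1,k}$, so only the last row contributes to the derivative of the determinant. By \eqref{ortho}, its logarithmic derivative is $-np_1$. Therefore
\begin{equation}\label{diffid}
\partial_s\log D_n(s)=-nA_1,\qquad\mbox{where}\quad A(z):=\frac{p(z)}{(z-\theta)^n}=1+\frac{A_1}z+\bigO(z^{-2}).
\end{equation}

\subsection{The RH problem for $Y$}

In this subsection, constants may depend on $n$ and $s$. Let $W=e^{n\phi}$ and $Q=A/W$. By the reflection formula,
\begin{equation}\label{Q}
Q(z)=(-1)^np(z)e^{nsz}\frac{\Gamma(\theta+z)^n}{\Gamma(1+\theta-z)^n}=\Big(\frac{\sin\pi(\theta-z)}{\pi}\Big)^np(z)w(z).
\end{equation}
Thus $Q$ is analytic for $\re z>-\theta$ and vanishes to order at least $n$ at $\theta+1,\theta+2,\ldots$. Stirling's formula gives $Q(x+it)=\bigO((1+|t|)^{2nx})$. Define
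\begin{equation}\label{B}
B(z)=\frac1{2i}\int_{x_1+i\mathbb R}\frac{Q(u)\,du}{\sin\pi(z-u)},\qquad -\theta<x_1<\re z<x_1+1.
\end{equation}
By Cauchy's theorem, $B$ does not depend on $x_1$ and is analytic for $\re z>-\theta$. Moreover,
\begin{equation}\label{Beq}
B(z)+B(z+1)=Q(z),\qquad B(z)=\bigO\big((1+|\im z|)^{2nx_1}\big).
\end{equation}

\begin{lemma}\label{lem:AR}
The function $\widetilde A(z):=W(z)B(z+1)$ is analytic in $\re z\ge0$ and tends to $1$ as $z\to\infty$ there.
\end{lemma}

\begin{proof}
Take $x_1\in(\theta,\theta+1)$ in \eqref{B}. For $j<n$, the function
\[
\sin^n\pi(\theta-u)\;\partial_z^j\frac1{\sin\pi(z-u)}\Big|_{z=\theta+1}
\]
is a homogeneous polynomial of degree $n-1$ in $\sin\pi u$ and $\cos\pi u$, so it belongs to $\mathcal E_n$. By \eqref{ortho} and \eqref{Q}, $B$ vanishes to order at least $n$ at $\theta+1$. By \eqref{Beq}, the same holds at $\theta+2,\theta+3,\ldots$. These zeros cancel the poles of $W$.

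Next, $\widetilde A=A-WB$. In the strip $0\le\re z\le1$, \eqref{Beq} with $x_1=\re z-\theta_0$ shows that $WB\to0$ at infinity. For $\re z\ge1$ we have
\[
\widetilde A(z)=A(z)-\frac{e^{-ns}\widetilde A(z-1)}{(\theta-z)^n(\theta+z-1)^n}.
\]
For large $|z|$, the coefficient of $\widetilde A(z-1)$ is at most $\frac12$ in modulus. Induction on $\lfloor\re z\rfloor$ shows that $\widetilde A$ is bounded, and then $\widetilde A-A\to0$.
\end{proof}

We define $Y=(Y_1,Y_2)$, with the lenses already opened, by
\begin{equation}\label{Y}
Y(z)=\begin{cases}(A(z),-B(z+1)),&z\in\Omega_L,\\ (A(z),B(z)),&z\in\mathcal L,\\ (\widetilde A(z),B(z)),&z\in\Omega_R.\end{cases}
\end{equation}
The second entry is restricted to $\mathbb S=\{|\re z|\le\frac12\}$. Let $\Sigma=\II\cup\Sigma_L\cup\Sigma_R$.

\subsubsection*{RH problem for $Y$}
\begin{itemize}
\item[(a)] $Y_1$ is analytic in $\CC\setminus\Sigma$, $Y_2$ is analytic in $\mathbb S\setminus\Sigma$, and $Y_2(\frac12+it)=-Y_2(-\frac12+it)$.
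\item[(b)] For $|\re z|<\theta_0$ we have $Y=(Q,B)\,\mathsf L\,\mathrm{diag}(W,1)$, where $Q$ and $B$ are analytic and
\[
\mathsf L=\mat1{-1}01\mbox{ in }\Omega_L,\qquad \mathsf L=I\mbox{ in }\mathcal L,\qquad \mathsf L=\mat10{-1}1\mbox{ in }\Omega_R.
\]
\item[(c)] $Y_1$ and $Y_2$ are bounded, and $Y_1(z)\to1$ as $z\to\infty$.
\end{itemize}
Condition (b) is the first identity in \eqref{Beq}. The bound on $Y_2$ follows from \eqref{Beq}, with $x_1=0$ in $\Omega_L$ and $x_1=-\frac34\theta_0$ elsewhere.

\subsection{First transformation: $Y\mapsto S$}

Let $S=(Y_1e^{-ng_1},Y_2e^{-ng_2})$. By Proposition \ref{prop:g}, $S$ also satisfies (a) and (c). With $\sigma_3=\mathrm{diag}(1,-1)$, condition (b) becomes
\begin{equation}\label{S}
S=e^{\frac n2(h\circ I_1+h\circ I_2)}\,(Q,B)\,\mathsf L\,e^{\frac n2\varphi\sigma_3}.
\end{equation}
The scalar prefactor is analytic across $\II$, including at $\pm ib$. Hence $S_R=S_LJ_S$, where $J_S$ is given on $\Sigma_L$, $\Sigma_R$ and $\II$ respectively by
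\begin{equation}\label{JS}
\mat1{e^{-n\varphi}}01,\qquad \mat10{-e^{n\varphi}}1,\qquad \mathsf J\mat1{-e^{-n\varphi_R}}01,\qquad\mbox{with }\mathsf J:=\mat01{-1}0.
\end{equation}

\section{Local parametrices and the $S\mapsto P$ transformation}\label{sec:loc}

The large parameter of the analysis is $\Lambda:=na^3\asymp n(s_*-s)^{3/2}$.

\subsection{Local parametrices near $\pm ib$}

In $\mathcal D$, put $\tau=n^{1/3}\eta$, so that $n\varphi=\frac43\tau^3$. With $\Phi$ and $U$ as in Appendix \ref{app}, define
\[
\Psi=\Phi(\tau^2)\,\mathsf L\,e^{\frac n2\varphi\sigma_3},\qquad \Psi_0=\tau^{-\sigma_3/2}U.
\]
By \eqref{S}, $S\Psi^{-1}$ is analytic in $\mathcal D$. A direct check gives $\Psi_{0,R}=\Psi_{0,L}\mathsf J$ on $\II\cap\mathcal D$. Since $|n\varphi|\asymp\Lambda$ on $\mathcal A$, \eqref{Airy} yields
\begin{equation}\label{Min}
M_{\rm in}:=\Psi^{-1}\Psi_0=I-\frac{\mathsf E}{36n\varphi}+\bigO(\Lambda^{-2})\quad\mbox{on }\mathcal A,\qquad \mathsf E=\mat1{-6i}{-6i}{-1}.
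\end{equation}
Near $-ib$ we set $M_{\rm in}(z)=\overline{M_{\rm in}(\bar z)}$. In both disks, the only jump of $SM_{\rm in}$ is $\mathsf J$ on $\II$, and $SM_{\rm in}=\bigO(|z\mp ib|^{-1/4})$.

\subsection{Second transformation: $S\mapsto P$}

Let $\chi_0(z)=\max\{0,1-\mathrm{dist}(z,\Sigma)/(\epsilon a)\}$. For $|z\mp ib|\ge ra$, define
\[
M_{\rm out}=\mat10{\chi_0e^{n\varphi}}1\mbox{ on }\mathcal N_R,\qquad M_{\rm out}=\mat1{\chi_0e^{-n\varphi}}01\mbox{ on }\mathcal N_L\cup\mathcal N_0,
\]
and $M_{\rm out}=I$ elsewhere. By \eqref{JS}, the only jump of $SM_{\rm out}$ is again $\mathsf J$ on $\II$.

Let $\chi$ be a smooth function with $\chi(\bar z)=\chi(z)$ and $|\nabla\chi|\le C/a$. We take it equal to $1$ for $|z\mp ib|\le ra$ and to $0$ outside the disks $|z\mp ib|<2ra$. Set
\[
P=SM,\qquad M=\chi M_{\rm in}+(1-\chi)M_{\rm out}.
\]
Where $M\ne I$, both entries of $S$ are defined. For large $\Lambda$ the matrix $M$ is invertible, and $P$ has the following properties.

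\subsubsection*{$\bar\partial$-problem for $P$}
\begin{itemize}
\item[(a)] $P_1$ and $P_2$ are locally Lipschitz in $\CC\setminus\II$ and $\mathbb S\setminus\II$, and $P_2(\frac12+it)=-P_2(-\frac12+it)$. They satisfy $\bar\partial P=P\mu$, where $\mu=M^{-1}\bar\partial M$.
\item[(b)] $P_R=P_L\mathsf J$ on $(-ib,ib)$.
\item[(c)] As $z\to\infty$, $P_1\to1$ and $P_2=\bigO(1)$. As $z\to\pm ib$, $P=\bigO(|z\mp ib|^{-1/4})$.
\end{itemize}
The matrix $\mu$ is supported on the two annuli and on the closure of $\mathcal N=\mathcal N_R\cup\mathcal N_L\cup\mathcal N_0$. By \eqref{Min} and Lemma \ref{lem:sign},
\begin{equation}\label{mu}
\mu=-\bar\partial\chi\,\frac{\mathsf E}{36n\varphi}+\bigO\Big(\frac1{a\Lambda^2}\Big)\quad\mbox{on }\mathcal A.
\end{equation}
The conjugate formula holds on the other annulus, and $|\mu|\le Ca^{-1}(2+|z|/a)^{-\epsilon\Lambda}$ on the rest of $\mathcal N$. Since $\mathcal N$ lies in a strip of width $\bigO(a)$, for large $\Lambda$ we get
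\begin{equation}\label{munorm}
\|\mu\|_{L^\infty}\le\frac C{a\Lambda},\qquad \|\mu\|_{L^1}\le\frac{Ca}\Lambda.
\end{equation}

\section{Global parametrix}\label{sec:glob}

We now solve the problem for $P$ with $\mu=0$. Let $\nu(v)=\big(\frac{v^2+c^2}{v^2+a^2}\big)^{1/2}$, with cuts $\pm[ic,ia]$ and $\nu(\infty)=1$. Define $N=(N_1,N_2)$ by
\[
N_1(z)=\nu(I_1(z)),\qquad N_2(z)=\mathrm{sgn}(\re z)\,\nu(I_2(z)).
\]
The map $I_2$ sends the half-lines $\pm(ib,i\infty)$ onto the cuts of $\nu$, so $N_2$ is analytic across them. By Lemma \ref{lem:J}, $N$ satisfies (a)--(c) with $\mu=0$. It has no zeros, and by \eqref{Jder},
\[
N_j^2=I_j',\qquad N_1(z)=1+\bigO(z^{-2})\quad\mbox{as }z\to\infty.
\]
The function $N\Psi_0^{-1}$ has no jump in $\mathcal D$, and its singularity at $ib$ is removable. As $N$ is unbounded at $ib$, its leading term is a multiple of the first row of $\Psi_0$. Therefore
\begin{equation}\label{ratio}
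N_2(z)/N_1(z)\to-i\qquad\mbox{as }z\to ib.
\end{equation}

\begin{lemma}\label{lem:kernel}
For $z\ne z'$ in the support of $\mu$ and $j,l\in\{1,2\}$,
\[
|N_j(z)|\le C,\qquad \Big|\frac{N_j(z)N_l(z')}{I_j(z)-I_l(z')}\Big|\le C\Big(\frac1{|z-z'|}+\frac1a\Big).
\]
\end{lemma}

\begin{proof}
Since $|z\mp ib|\ge ra$, the scaling of Section \ref{sec:contours} gives $|I_j(z)\mp ia|\ge a/C$. This proves the first bound, because $N_j^2=1-\frac{c/\pi}{I_j^2+a^2}$.

Let $d=\min\{|z-z'|,ra\}$. The function $I_j$ continues analytically to the open disk of radius $d$ about $z$ as a right inverse of $J$. It is therefore univalent there and omits the value $I_l(z')$. By Koebe's one-quarter theorem,
\[
|I_j(z)-I_l(z')|\ge\tfrac d4|N_j(z)|^2.
\]
Exchanging the two points gives the same bound with $|N_l(z')|^2$. We take the geometric mean.
\end{proof}

\section{Comparison of $P$ with the global parametrix}\label{sec:conv}

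\begin{proposition}\label{prop:A1}
There is $\Lambda_0$ such that, uniformly for $s\in[s_0,s_*)$ with $\Lambda\ge\Lambda_0$,
\[
A_1=nF'(s)-\frac{G'(s)}n+\bigO(a\Lambda^{-2}).
\]
\end{proposition}

\begin{proof}
\emph{Reduction to a scalar function.} We glue the two entries of $P$ by setting
\[
R(v)=\begin{cases}P_1(z)/N_1(z),&v=I_1(z)\in\mathrm{ext}\,\gamma,\\ P_2(z)/N_2(z),&v=I_2(z)\in\mathrm{int}\,\gamma.\end{cases}
\]
Since $P$ and $N$ have the same jump and the same antiperiodicity, $R$ is continuous across $\gamma$ and across $(-ic,ic)$. It is bounded near $\pm ia$, hence analytic there. Near $\pm ic$ it is $\bigO(|v\mp ic|^{-1/2})$, and it tends to $1$ at $\infty$.

Let $dA$ denote area measure. Under $v=I_l(z)$, the identity $I_l'=N_l^2$ gives $\bar\partial R\,dA(v)=(P\mu)_lN_l\,dA(z)$, which is integrable. We apply the Cauchy--Pompeiu formula to $R$. Small circles around $\pm ic$ contribute nothing in the limit, and we obtain
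\begin{equation}\label{inteq}
P_j(z)=N_j(z)+\frac1\pi\sum_{l=1}^2\int\frac{N_j(z)N_l(z')}{I_j(z)-I_l(z')}\,(P\mu)_l(z')\,dA(z').
\end{equation}

Let $\|\cdot\|$ be the supremum norm on the support of $\mu$. We know that $\|P\|<\infty$. Lemma \ref{lem:kernel} and \eqref{munorm} give
\[
\|P-N\|\le C\big(a\|\mu\|_{L^\infty}+a^{-1}\|\mu\|_{L^1}\big)\|P\|\le C\Lambda^{-1}\|P\|.
\]
Hence $\|P-N\|=\bigO(\Lambda^{-1})$ for $\Lambda\ge\Lambda_0$.

Now let $z\to-\infty$ along the real axis. There $P_1=Ae^{-ng_1}=1+(A_1-nF')/z+\bigO(z^{-2})$. The real parts of the $I_l(z')$ are bounded on the support of $\mu$, so dominated convergence applies in \eqref{inteq}. We get
\[
A_1-nF'=\frac1\pi\int P\mu N^T\,dA=\frac1\pi\int N\mu N^T\,dA+\bigO(a\Lambda^{-2}).
\]

\emph{The first correction.} The function $N\mathsf EN^T/\varphi$ has no jump on $\II\cap\mathcal D$, and is meromorphic in $\mathcal D$ with its only pole at $ib$. For any such function $f$, Stokes' theorem gives $\frac1\pi\int_{\mathcal D} f\,\bar\partial\chi\,dA=-\mathrm{Res}_{ib}f$. The two annuli give conjugate contributions, so by \eqref{mu},
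\[
A_1=nF'+\frac{r_1}n+\bigO(a\Lambda^{-2}),\qquad r_1=\frac1{18}\,\re\mathop{\mathrm{Res}}_{z=ib}\frac{N_1^2-N_2^2-12iN_1N_2}{\varphi}.
\]
By \eqref{Iexp} and \eqref{ratio},
\begin{align*}
(N_1^2-N_2^2)\,dz&=\big(2+6d_3\xi^2+\bigO(\xi^4)\big)\,d\xi,\\
iN_1N_2\,dz&=\big(1+(3d_3-2d_2^2)\xi^2+\bigO(\xi^4)\big)\,d\xi.
\end{align*}
The residue in $z$ is half the residue in $\xi$. Lemma \ref{lem:local} therefore gives
\[
r_1=\frac{4d_2^2-5d_3+5\rho}{8\alpha}=\frac1{12}\frac d{ds}\log\big(\alpha|J_2|^{-3/2}\big)+\frac{d_2^2-d_3}{2\alpha}.
\]
With $y=1+\pi c=1+\pi^2F''$, we have $|J_2|^2=\pi^2y/(y-1)$, $\pi^2a^2=y(y-1)$ and $dy/ds=-\pi^2/\alpha$. Hence
\[
\frac{d_2^2-d_3}{2\alpha}=\frac1{48}\Big(8+\frac1y+\frac3{y-1}\Big)\frac{dy}{ds}.
\]
Adding the two terms, we find
\[
r_1=\frac d{ds}\Big(\frac{\log\alpha}{12}+\frac{\log(y-1)}8-\frac{\log y}{24}+\frac y6\Big)=-G'(s).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}: the Laplace transform}\label{sec:D}

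Let
\[
E_n(s)=\log D_n(s)+n^2F(s)+\frac{\log n}{12}-G(s)-\zeta'(-1).
\]
By \eqref{diffid} and Proposition \ref{prop:A1}, $|E_n'(s)|\le Cn^{-1}(s_*-s)^{-5/2}$ whenever $s\ge s_0$ and $n(s_*-s)^{3/2}$ is large enough. Fix a large $x$, and put $s_x=s_*-\sigma xn^{-2/3}$. Integration gives
\begin{equation}\label{Eint}
\sup_{s_0\le s\le s_x}|E_n(s)-E_n(s_x)|\le Cx^{-3/2},
\end{equation}
with $C$ independent of $x$ and $n$.

By \eqref{TW} and the continuity of $F_{\rm GUE}$, we have $D_n(s_x)\to F_{\rm GUE}(-x)$ as $n\to+\infty$. By \eqref{Fexp} and \eqref{G},
\begin{equation}\label{Gsmall}
n^2F(s_x)\to\frac{x^3}{12},\qquad G(s_x)-\frac{\log n}{12}\to\frac{\log2}{24}-\frac{\log x}8.
\end{equation}
Thus $\lim_nE_n(s_x)$ exists, and by \eqref{TWtail} it tends to $0$ as $x\to+\infty$. An admissible sequence lies in $[s_0,s_x]$ for some $s_0$ independent of $x$ and for all large $n$. Letting first $n\to+\infty$ and then $x\to+\infty$ in \eqref{Eint} proves \eqref{mainD}.

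\section{Proofs of \eqref{mainP} and Theorem \ref{thm:cor}}\label{sec:P}

Let $s$ be admissible, and write $\delta=s_*-s$, $\kappa=n|F'(s)|$ and $V=F''(s)$. By Proposition \ref{prop:c}, $F'''=\bigO(1)$ and
\begin{equation}\label{sizes}
V\asymp\delta,\qquad \kappa\asymp n\delta^2,\qquad G'(s)=\bigO(\delta^{-1}),\qquad \frac V{1+\kappa}=\bigO(n^{-1/2}).
\end{equation}

We use two facts about log-concave functions. First, their marginals are log-concave \cite{Pr}. Second, if log-concave probability densities converge weakly to a continuous density, then they converge uniformly \cite[Proposition 2]{CS}.

The variables $\log\omega_{i,j}$ have a log-concave joint density, and $\log Z_n$ is a convex function of them. Hence
\[
\mathsf P(x)=\PP(\log Z_n\le x)\qquad\mbox{and}\qquad \mathsf D(x)=D_n(x/n)
\]
are log-concave in $x$. Bounding $Z_n$ below by the weight of one path shows that its negative moments are finite. By Fubini's theorem,
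\begin{equation}\label{Mellin}
\int_{\mathbb R}e^{-\kappa x}\mathsf D(x)\,dx=\Gamma(\kappa)\,\EE Z_n^{-\kappa},\qquad \int_{\mathbb R}e^{-\kappa x}\mathsf P(x)\,dx=\frac{\EE Z_n^{-\kappa}}\kappa.
\end{equation}
Let $X$ and $T$ be random variables with densities proportional to the first and second integrand respectively.

\begin{proof}[Proof of Theorem \ref{thm:cor} (a)]
By \eqref{sizes}, the hypotheses on $\kappa$ are equivalent to the admissibility of $s$. For fixed $u\in\mathbb R$, the shift $u/(n\sqrt V)$ is $o(\delta)$, because $n\delta^{3/2}\to+\infty$. So \eqref{mainD}, \eqref{sizes} and Taylor's formula give
\[
e^{-\kappa u/\sqrt V}\,\frac{\mathsf D(ns+u/\sqrt V)}{\mathsf D(ns)}\longrightarrow e^{-u^2/2}.
\]
The left-hand side is log-concave in $u$, so it is eventually dominated by $Ce^{-|u|/4}$. The convergence thus holds in $L^1(\mathbb R)$. With \eqref{Mellin}, this proves \eqref{mom}. It also shows that $\sqrt V(X-ns)$ converges in law to a standard Gaussian.
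\end{proof}

\begin{proof}[Proof of \eqref{mainP}]
We have $\mathsf D(x)=\int\mathsf P(x+u)e^{u-e^u}du$. Hence $X$ has the law of $T-\log\mathsf G$, where $\mathsf G$ is an independent Gamma variable of shape $1+\kappa$.

Put $\ell=\log(1+\kappa)$. The mean of $\log\mathsf G-\ell$ and its variance are both $\bigO(1/(1+\kappa))$. By \eqref{sizes}, $\sqrt V(\log\mathsf G-\ell)\to0$ in probability. Therefore $\sqrt V(T-ns-\ell)$ also converges in law to a standard Gaussian. Its density is log-concave, so it converges uniformly. Combining this with \eqref{Mellin} and \eqref{mom}, we obtain
\begin{equation}\label{local}
\mathsf P(x)\sim\frac{e^{\kappa(x-ns)}D_n(s)}{\Gamma(1+\kappa)}\qquad\mbox{whenever}\quad x=ns+\log(1+\kappa)+o(1).
\end{equation}

We apply \eqref{local} to the admissible sequence $\tilde s=s-\ell/n$. Note that $\ell=\bigO(\log n)$, and that
\[
\tilde\kappa:=n|F'(\tilde s)|=\kappa+V\ell+\bigO(\ell^2/n).
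\]
By \eqref{sizes}, $(\tilde\kappa-\kappa)/(1+\kappa)=\bigO(n^{-1/2}\log n)$. So $\log(1+\tilde\kappa)=\ell+o(1)$, and the choice $x=ns$ is allowed. This gives
\[
\mathsf P(ns)\sim\frac{e^{\tilde\kappa\ell}D_n(\tilde s)}{\Gamma(1+\tilde\kappa)}.
\]
Since $\psi(1+\kappa)=\ell+\bigO(1/(1+\kappa))$, the same estimate yields
\[
\log\Gamma(1+\tilde\kappa)=\log\Gamma(1+\kappa)+(\tilde\kappa-\kappa)\ell+o(1).
\]
Finally, $\ell/(n\delta)\to0$ and $\ell^3/n\to0$, so \eqref{mainD} gives $D_n(\tilde s)\sim D_n(s)e^{-\kappa\ell-V\ell^2/2}$. These three relations prove \eqref{mainP}. The constants $C_1,\ldots,C_6$ follow from Stirling's formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cor} (b) and (c)]
In both cases $\delta=\bigO(n^{-1/2})$. Thus $n^2\delta^5\to0$, and $e^{G(s)}\sim(2\sigma^3)^{-1/12}V^{-1/8}$.

For (b), \eqref{Fexp} gives $\delta=2(\sigma^3\kappa/n)^{1/2}(1+\bigO(n^{-1/2}))$ and $V\sim(\kappa/(\sigma^3n))^{1/2}$. The function $\kappa n\delta-n^2F(s_*-\delta)$ is stationary at this $\delta$, and its value there is
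\[
\tfrac43(\sigma\kappa)^{3/2}\sqrt n+\beta\kappa^2+o(1).
\]
We substitute these expressions in \eqref{mom} and \eqref{mainD}.

For (c), take $s=s_x$. Then $\kappa=\kappa_0+o(1)$, $V\ell^2\to0$, and $n^2F(s)=\frac{x^3}{12}-\beta\kappa_0^2+o(1)$. The second relation in \eqref{Gsmall} remains valid up to $o(1)$. The formula now follows from \eqref{mainD}, \eqref{mainP} and \eqref{TWtail}. Its right-hand side is not identically $1$, since its derivative at $\kappa_0=0$ is Euler's constant.
\end{proof}

\appendix
\section{Airy model problem}\label{app}

For $k=-1,0,1$, let $u_k(x)=2\sqrt\pi\,e^{-\pi ik/3}\mathrm{Ai}(e^{2\pi ik/3}x)$. By \cite[\S9.2 and \S9.7]{DLMF}, we have $u_0=u_1+u_{-1}$. Moreover, as $\tau\to\infty$, uniformly for $|\arg\tau-\frac{2\pi k}3|\le\frac\pi3$,
\begin{align*}
u_k(\tau^2)&=\tau^{-1/2}e^{-\frac23\tau^3}\Big(1-\frac5{48\tau^3}+\bigO(\tau^{-6})\Big),\\
-u_k'(\tau^2)&=\tau^{1/2}e^{-\frac23\tau^3}\Big(1+\frac7{48\tau^3}+\bigO(\tau^{-6})\Big).
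\end{align*}
Define
\[
\Phi=\mat{u_1}{-u_{-1}}{-u_1'}{u_{-1}'},\qquad U=\mat1{-i}1i.
\]
The matrix $\Phi$ is entire, and its determinant is a nonzero constant.

The regions $\Omega_R$, $\mathcal L$, $\Omega_L$ correspond to $\arg\tau$ in $(0,\frac\pi3)$, $(\frac\pi3,\frac{2\pi}3)$, $(\frac{2\pi}3,\pi)$. In these regions, the first row of $\Phi\mathsf L$ is $(u_0,-u_{-1})$, $(u_1,-u_{-1})$, $(u_1,-u_0)$ respectively, and the second row is minus its derivative. We apply the expansions above with $\tau$ in the first column and with $e^{-\pi i}\tau$ in the second. This gives, uniformly for $0\le\arg\tau\le\pi$,
\begin{equation}\label{Airy}
\Phi(\tau^2)\,\mathsf L\,e^{\frac23\tau^3\sigma_3}=\tau^{-\sigma_3/2}U\Big(I+\frac{\mathsf E}{48\tau^3}+\bigO(\tau^{-6})\Big),\qquad \mathsf E=U^{-1}\mat{-5}007U\sigma_3.
\end{equation}

\end{document}
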